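# Holomorphic vertex operator algebras of central charge 24 with more than 7920 automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lam and Shimakura completed the proof that a strongly regular holomorphic vertex operator algebra $V$ of central charge 24 is determined by its Lie algebra $V_1$, provided $V_1\ne0$. We replace that proviso by the weaker one that $V$ has more than 7920 automorphisms. This brings the moonshine module into the theorem. More precisely, if $V_1=0$ then $\operatorname{Aut}V$ is finite. Unless $V$ is the moonshine module, this group is $PSL_2(7)$, $SL_2(7)$, $PSL_2(11)$, $A_7$ or $M_{11}$, or has order dividing 84 or 2160. Unitarity is not assumed.

## 1. Introduction

A vertex operator algebra (VOA) is *strongly regular* if it is rational, $C_2$-cofinite, self-contragredient and of CFT type. Throughout, $V$ is a strongly regular holomorphic VOA of central charge 24 over $\mathbb C$.

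### Known results

There are exactly 70 such $V$ with $V_1\neq0$, and each is determined by the Lie algebra $V_1$. The last six cases are the main theorem of Lam and Shimakura [LS]. Later work gave uniform proofs and computed the 70 automorphism groups [MS, BLS].

For $V_1=0$, Frenkel, Lepowsky and Meurman [FLM] conjectured that $V$ is the moonshine module $V^\natural$. To my knowledge this is open. It is known under each of the following additional hypotheses:

* $V_2$ is isomorphic to the Griess algebra (Dong–Griess–Lam [DGL]).
* $V$ is framed (Lam–Yamauchi [LY]), or just contains two orthogonal Ising vectors (Abe–Lam–Yamada [ALY, Appendix A]).
* $\operatorname{Aut}V$ is the Monster and further conditions hold (Chen–Lam–Shimakura [CLS]).
* $V$ is a suitable cyclic orbifold of the Leech lattice VOA $V_\Lambda$ (Carnahan [Ca]).

Carnahan, Komuro and Urano [CKU] restricted the possible trace functions of individual automorphisms.

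### New results

**Theorem A.** *If $V$ has more than $7920$ automorphisms, then $V$ is determined up to isomorphism by $V_1$. That is, $V$ is $V^\natural$ or one of the 70 VOAs with $V_1\ne0$.*

If $V_1\neq0$, then $V$ has infinitely many inner automorphisms. So Theorem A extends the theorem of [LS], and its hypothesis holds for all 71 known examples. It follows from that theorem and the next one. When $V_1=0$, the inertia group studied in [LS] is all of $\operatorname{Aut}V$.

**Theorem B.** *Let $V_1=0$ and $G=\operatorname{Aut}V$.*

1. *$G$ is finite.*
2. *If $V\not\cong V^\natural$, then either $G$ is one of $PSL_2(7)$, $SL_2(7)$, $PSL_2(11)$, $A_7$, $M_{11}$, or $|G|$ divides $84$ or $2160$.*
3. *If $V\not\cong V^\natural$, then $G$ has no noncyclic abelian subgroup of order 8, and every element order lies in $\{1,\dots,8,11,12,14,15\}$.*

Here $7920=|M_{11}|$, and every other group in (2) has order at most 2520. By (3), a single automorphism of order 9, 10, 13 or at least 16 forces $V\cong V^\natural$. Nothing is assumed about its trace, its twisted module or the Griess algebra.

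I do not prove the full conjecture of [FLM]. A counterexample with very few automorphisms is not excluded.

### Method

The reverse orbifold method of [LS] needs an orbifold with nonzero weight one space. We show that in a counterexample every nontrivially twisted module instead has a unique ground state of weight less than 1. Coupling this state to a free boson produces an affine $\mathfrak{sl}_2$. Its Weyl element acts as a reflection on the modules of the fixed-point algebra.

This device is due to Paquette, Persson and Volpato [PPV; Vo, Theorems 1 and 2], who used it to prove that certain orbifolds return the original VOA. We apply it to all elements of an abelian group at once. The resulting reflection systems are very restricted, and products of reflections give new automorphisms of $V$. Together these two effects bound $G$.

From now on $V_1=0$ and $G=\operatorname{Aut}V$. We write $\mathbf e(x)=e^{2\pi ix}$ and $q=\mathbf e(\tau)$. The $p$-part of $|G|$ is $|G|_p$.

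## 2. The group $G$ is finite

Let $(\cdot|\cdot)$ be the invariant form with $(\mathbf 1|\mathbf 1)=1$. Let $o(v)$ be the zero mode of $v$, and let $P_n$ be the space of primary vectors of weight $n$. At central charge 24, the Virasoro vacuum module and the Verma modules of positive weight are irreducible. By induction on $n$, the form is therefore nondegenerate on each $P_n$.

The constant 4620 below is Norton's; see [Ma].

**Lemma 2.1.** *Let $u,v\in P_n$.*

(a) *$\operatorname{tr}_{V_2}o(u)o(v)$ equals $4620\,(u|v)$ if $n=2$, and $-564\,(u|v)$ if $n=3$.*

(b) *If $n\geq3$ and $o(u)$ vanishes on $V_m$ for all $m<n$, then $u=0$.*

*Proof.* Put $Z(x)=\operatorname{tr}_V o(x)q^{L_0-1}$ and $\sum_m u[m]z^{-m-1}=e^{nz}Y(u,e^z-1)$. By Zhu's theorem [Zh], $Z(u[m]v)$ is a weakly holomorphic modular form of weight $2n-m-1$ for $SL_2(\mathbb Z)$. It has at most a simple pole and has constant term zero.

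Zhu's recursion expresses $f=\operatorname{tr}_V o(u)o(v)q^{L_0-1}$ as $Z(u[-1]v)$ plus a linear combination of the products $E_{2k}Z(u[2k-1]v)$. Separating the term $k=1$ gives
$$f=f_0+E_2f_1,\qquad f_1=\tfrac1{12}Z(u[1]v).$$
Here $E_2=1-24q-72q^2-\cdots$, and $f_0$ is modular of weight $2n$.

We have $u_{(2n-1)}v=(-1)^n(u|v)\mathbf 1$. The coefficient of $z^{-2}$ in $e^{nz}(e^z-1)^{-2n}$ is $(-1)^{n-1}(n-1)!^2/(2n-1)!$. Hence
$$Z(u[1]v)=\alpha q^{-1}+O(q),\qquad \alpha=-\frac{(n-1)!^2}{(2n-1)!}(u|v).$$

(a) We have $f=O(q)$, and there are no nonzero cusp forms of weight below 12. This determines $f_1$ and $f_0$:
$$\begin{aligned}
n=2:\quad 12f&=\alpha\bigl(E_2E_4^2E_6/\Delta-E_4(j-1008)\bigr)=-332640\,\alpha q+\cdots,\\
n=3:\quad 12f&=\alpha\bigl(E_2E_4(j-984)-E_6(j-264)\bigr)=203040\,\alpha q+\cdots.
\end{aligned}$$
Substitute $\alpha=-(u|v)/6$ and $\alpha=-(u|v)/30$ respectively.

(b) For $n=3$ use (a). Suppose $n\ge4$ and $u\ne0$, and choose $v$ with $\alpha\neq0$. Then $f\ne0$, since $E_2$ is not a quotient of modular forms. By hypothesis $f$ vanishes to order $r\geq n-1$ at $q=0$.

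Write $'$ for $q\,d/dq$, and put $m=f_0/f_1$. Ramanujan's identity $12E_2'=E_2^2-E_4$ gives
$$12(f'f_1-ff_1')-f^2=f_1^2\bigl(-E_4+12(m'-E_2m/6)-m^2\bigr).$$
The right side is modular of weight $4n$. The left side is holomorphic and vanishes to order exactly $r-1$ at $q=0$. The valence formula gives $n-2\leq n/3$, a contradiction. ∎

**Proof of Theorem B(1).** Since $V$ is finitely generated, $G$ is an algebraic group [DG]. Its Lie algebra consists of derivations $\delta$ commuting with the Virasoro algebra. We show that $\delta=0$.

For $a,b\in V_2$ put $w(a,b)=a_{(0)}b-\frac12L_{-1}(a_{(1)}b)$. As $V_1=0$, the commutator formula gives $w(a,b)\in P_3$ and $[o(a),o(b)]=o(w(a,b))$. For $u\in P_3$, skew symmetry gives
$$(u|w(a,b))=(a_{(2)}u|b)=-(o(u)a|b).$$

Choose $u\in P_3$ such that $\operatorname{tr}_{V_2}\delta\, o(x)=(u|x)$ for all $x\in P_3$. The vector $\delta a$ is primary. The weight two formula of Lemma 2.1(a) also holds with the conformal vector as second argument, since $Z(\delta a)$ is a cusp form of weight 2 and so vanishes. Therefore
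$$4620(\delta a|b)=\operatorname{tr}_{V_2}[\delta,o(a)]o(b)=\operatorname{tr}_{V_2}\delta[o(a),o(b)]=-(o(u)a|b).$$
So $\delta=-o(u)/4620$ on $V_2$. Lemma 2.1(a) now gives $(u|x)=\frac{564}{4620}(u|x)$ for all $x\in P_3$. Thus $u=0$ and $\delta V_2=0$.

Suppose $\delta a\neq0$ with $a\in V_n$ and $n$ minimal. Then $n\ge3$, the vector $\delta a$ is primary, and $o(\delta a)=[\delta,o(a)]$ vanishes in weights below $n$. This contradicts Lemma 2.1(b). ∎

## 3. Twisted modules and reflections

Each $g\in G$ has a unique irreducible twisted module $V(g)$ [DLM]. Put $T_g=\operatorname{tr}_Vg\,q^{L_0-1}$. Then $\operatorname{ch}V(g)(\tau)=T_g(-1/\tau)$ by [EMS, Proposition 5.5].

Write $\rho(X)$ for the lowest weight of a module $X$. Möller [Mö] proved that $\rho(V(g))\ge0$. We need strict inequality.

**Lemma 3.1.** *If $g\ne1$, then $\rho(V(g))>0$.*

*Proof.* Write $V=V^g\oplus V'$, where $V'$ is the sum of the other eigenspaces of $g$. Choose $u,v\in V'$ of minimal weight $k$ with $(u|v)\neq0$. They are primary, so $u_{(2k-1)}v$ is a nonzero multiple of $\mathbf 1$. Hence
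$$[u_{(k-1+m)},v_{(k-1-m)}]=\sum_{i=0}^{2k-1}\binom{k-1+m}{i}o(u_{(i)}v)$$
is a polynomial in $m$ of degree $2k-1$ whose leading coefficient is a nonzero scalar.

So no nonzero vector is killed by all the modes $u_{(k-1+m)}$ and $v_{(k-1-m)}$ with $0\le m<2k$. These modes map $V^g$ into $V'$. Thus
$$\dim V^g_r\le2\sum_{|m|<2k}\dim V'_{r+m}.$$
It follows that $\operatorname{ch}V^g(iy)\le C\operatorname{ch}V'(iy)$ for $0<y\le1$ and some constant $C$. The eigenvalues of $g$ on $V'$ have real part bounded away from 1. So there is $\epsilon>0$ with
$$\operatorname{ch}V(g)(i/y)=\operatorname{Re}T_g(iy)\le(1-\epsilon)\operatorname{ch}V(iy)=(1-\epsilon)\operatorname{ch}V(i/y).$$
The left side is at least $e^{2\pi(1-\rho(V(g)))/y}$. The right side is asymptotic to $(1-\epsilon)e^{2\pi/y}$ as $y\to0$. ∎

### Results quoted from orbifold theory

Let $A\le G$ be abelian. It acts projectively on each $V(g)$ with $g\in A$. Call $A$ *pointed* if all these actions can be made linear. Cyclic groups are pointed. Lemma 3.1 supplies the positivity hypothesis in the following results.

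**(O1)** [Mi2, CM, MT, DRX, DJX] The VOA $V^A$ is strongly regular. Each irreducible $V^A$-module occurs in $V(g)$ for exactly one $g\in A$. If $A$ is pointed, each $V(g)$ is a sum of $|A|$ inequivalent irreducible $V^A$-modules. These are simple currents, because the global dimension of $V^A$ is $|A|^2$.

**(O2)** [EMS, §3] For pointed $A$, the irreducible $V^A$-modules form an abelian group $D=D_A$ of order $|A|^2$. The function $Q(x)=-\rho(x)\bmod\mathbb Z$ is a nondegenerate quadratic form on $D$. With $B(x,y)=Q(x+y)-Q(x)-Q(y)$, we have
$$\operatorname{ch}_x(-1/\tau)=|A|^{-1}\sum_{y\in D}\mathbf e(B(x,y))\operatorname{ch}_y(\tau),\qquad \operatorname{ch}_{-x}=\operatorname{ch}_x.$$

**(O3)** [EMS, §4; Ya] The sum of the modules in an isotropic subgroup $I$ is a strongly regular VOA. Its irreducible modules are the sums over the cosets in $I^\perp/I$. The other cosets of $I$ give twisted modules. The same holds after tensoring $V^A$ with a lattice VOA.

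In particular $V$ corresponds to a subgroup $H=H^\perp$ of $D$, and $D/H\cong A$. We say that $x$ *lies over* $g$ if it occurs in $V(g)$. For $A'\leq A$, the elements over $A'$ map onto $D_{A'}$ by a homomorphism preserving $Q$. So their pairings can be computed in $D_{A'}$.

**(O4)** [DM2, Sh] An automorphism of $V^A$ that preserves $H$ extends to an automorphism of $V$ normalizing $A$. The extensions form a coset of $A$. They act on $A$ by the map induced on $D/H$.

### Reflections

Let $A$ be pointed. A *root* is a nonzero $d\in D$ with $\rho(d)<1$. Automorphisms of $V^A$ act on $D$ preserving $\rho$, so they permute the roots.

**Lemma 3.2.**

(a) *A root $d$ has $\rho(d)=1-1/k$ for an integer $k\geq2$, called its level. Its lowest weight space is one-dimensional, and $kd=0$. So there is a well-defined reflection*
$$r_d(x)=x-kB(x,d)\,d.$$

(b) *Let $d_1,\dots,d_t$ be pairwise orthogonal roots. Then $r_{d_1}\cdots r_{d_t}$ is induced by some $w\in\operatorname{Aut}V^A$ with $w^2=1$. Moreover, $w$ commutes with every automorphism of $V^A$ that fixes each $d_i$.*

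*Proof.* Write $W=V^A$, and write $W(x)$ for the module $x\in D$. Let $\mathfrak h$ have an orthogonal basis $\lambda_1,\dots,\lambda_t$ with $(\lambda_i,\lambda_i)/2=1-\rho(d_i)$. For a sufficiently divisible integer $m$, the lattice $K=\bigoplus m\mathbb Z\lambda_i$ is even. The pairs $(d_i,\lambda_i+K)$ then generate an isotropic subgroup for $W\otimes V_K$. By (O3) we obtain a strongly regular VOA
$$U=\bigoplus_{a\in\mathbb Z^t}W\Bigl(\sum a_id_i\Bigr)\otimes\mathcal F\Bigl(\sum a_i\lambda_i\Bigr),$$
where $\mathcal F(\mu)$ is the Heisenberg Fock module of charge $\mu$.

The Lie algebra $U_1$ is reductive [DM2]. Since $W_1=0$, the subalgebra $\mathfrak h$ is its own centralizer, and so is a Cartan subalgebra. Each $\lambda_i$ is a root of $U_1$, so $U_1$ is semisimple. The root space of $\lambda_i$ is the lowest weight space of $W(d_i)$, which is therefore one-dimensional.

The corresponding $\mathfrak{sl}_2$ has level $k_i=2/(\lambda_i,\lambda_i)$. This is a positive integer by integrability [DM3]. Hence $\rho(d_i)=1-1/k_i$, and $k_i\geq2$ by Lemma 3.1.

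Let $\tilde w$ be an inner automorphism of $U$ representing the product of the Weyl reflections in the $\lambda_i$. It preserves the commutant $W$ of $\mathfrak h$. Let $w$ be its restriction to $W$. An inner automorphism that is trivial on $\mathfrak h$ lies in the maximal torus, and so is trivial on $W$. Thus $w^2=1$.

If $z\in\operatorname{Aut}W$ fixes each $d_i$, then $z\otimes1$ extends to an automorphism $\tilde z$ of $U$, by uniqueness of simple current extensions. The commutator $[\tilde z,\tilde w]$ is inner and trivial on $\mathfrak h$. So $z$ commutes with $w$.

Finally, let $x\in D$. Choose $\mu\in\sum\mathbb Q\lambda_i$ with $(\mu,\lambda_i)\equiv B(x,d_i)\pmod{\mathbb Z}$ for all $i$. By (O3),
$$\bigoplus_aW\Bigl(x+\sum a_id_i\Bigr)\otimes\mathcal F\Bigl(\mu+\sum a_i\lambda_i\Bigr)$$
is a $U$-module. The product of exponentials defining $\tilde w$ acts on it. This operator sends charge $\mu$ to charge $\mu-\sum k_i(\mu,\lambda_i)\lambda_i$. So each $k_i(\mu,\lambda_i)$ is an integer, and $w$ sends $x$ to $x-\sum k_i(\mu,\lambda_i)d_i$. In particular $B(x,k_id_i)=0$ for all $x$, so $k_id_i=0$. ∎

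### Coordinates for cyclic groups

The following is a version of Carnahan's "unrolling" [Ca]. Let $g$ have order $n>1$, and let $D=D_{\langle g\rangle}$. Choose $x_0$ over $g$, and choose $\chi\in H$ with $B(x_0,\chi)=1/n$.

Let $h=h(g)$ be the order of $nQ(x_0)$ in $\mathbb Q/\mathbb Z$. It does not depend on $x_0$, and it divides $n$ because $nx_0\in H$. Using $ax_0$ for $g^a$, we find
$$h(g^a)=h\ \text{ if }\gcd(a,n)=1,\qquad h(g^a)=h/\gcd(h,a)\ \text{ if }a\mid n.\tag{1}$$

Put $N=nh$ and write $Q(x_0)=s/N$, so that $\gcd(s,h)=1$. Let
$$M=\{(a,m)\in\mathbb Z^2:m\equiv sa \bmod h\}.$$
Define a surjection $\varphi:M\to D$ by $\varphi(a,sa+hy)=ax_0+y\chi$. Then $\varphi(a,m)$ lies over $g^a$, and
$$Q(\varphi(a,m))=am/N.$$
The kernel of $\varphi$ is the radical of the associated bilinear form. Pairing with the basis $(0,h),(1,s)$ of $M$ gives
$$\ker\varphi=\{(a,m):n\mid a,\ \ m\equiv-sa\bmod N\}\supseteq N\mathbb Z^2.\tag{2}$$
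In particular $(a,0)$ lies in the kernel only if $N\mid a$, and $(0,m)$ only if $N\mid m$.

**Proposition 3.3.** *If $V(g)_1\ne0$ for some $g\in G$, then $V\cong V^\natural$.*

*Proof.* We use Carnahan's theorem [Ca]: if $\zeta\in\operatorname{Aut}V_\Lambda$ lifts a fixed-point-free isometry of the Leech lattice and $\rho(V_\Lambda(\zeta))>1$, then the orbifold of $V_\Lambda$ by $\zeta$ is $V^\natural$.

Choose $x_0$ with $\rho(x_0)=1$. Then $h=1$, and we take $s=0$. Thus $D=(\mathbb Z/n)^2$ with $Q(a,m)=am/n$ and $x_0=(1,0)$.

The modules $(a,0)$ form a holomorphic VOA $\tilde V$ with $\tilde V_1\neq0$. It has an automorphism $\zeta$ with $\tilde V^\zeta=V^g$, whose twisted module is the sum of the modules $(a,1)$. The orbifold of $\tilde V$ by $\zeta$ is $V$.

By [DM1], either $\tilde V_1$ is semisimple or $\tilde V\cong V_\Lambda$. A finite order automorphism of a nonzero semisimple Lie algebra has nonzero fixed vectors, but $\zeta$ has none in $\tilde V_1$. So $\tilde V\cong V_\Lambda$, and $\zeta$ lifts a fixed-point-free isometry.

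It remains to show that $\rho(a,1)>1$ for every $a$. If $\rho(a,1)=1$, then $a=0$, contrary to $V_1=0$. Suppose $d=(a,1)$ is a root of level $k$. From $kd=0$ and $Q(d)=1/k$ we get $k=n$ and $a=1$. Then $r_d(x_0)=(0,-1)$ is a submodule of $V$ with lowest weight 1, again a contradiction. ∎

**From now on assume $V\not\cong V^\natural$.** Thus no twisted module has a nonzero vector of weight 1.

**Proposition 3.4.** *Let $g$ have order $n>1$. There is exactly one root over $g$ in $D_{\langle g\rangle}$, and its level is $N=nh$. We have $a^2\equiv1\pmod h$ for all $a$ coprime to $n$. If $n=2$, then $h=1$.*

*Proof.* Put $F_{a,m}=\operatorname{ch}_{\varphi(a,m)}$ for $(a,m)\in M$, and $F_{a,m}=0$ otherwise. The indices matter only modulo $N$. The lattice $M$ is the annihilator of $\ker\varphi$ in $\mathbb Z^2$, and $|\ker\varphi/N\mathbb Z^2|=h$. So (O2) gives
$$F_{a,m}(\tau+1)=\mathbf e(-\tfrac{am}N)F_{a,m}(\tau),\qquad
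F_{a,m}(-1/\tau)=\frac1N\sum_{a',m'\bmod N}\mathbf e\bigl(\tfrac{am'+a'm}N\bigr)F_{a',m'}(\tau).$$
Set $Z_{a,l}=\sum_{m\bmod N}\mathbf e(-lm/N)F_{a,m}$. Then $Z_{a,l}(\tau+1)=Z_{a,l+a}(\tau)$ and $Z_{a,l}(-1/\tau)=Z_{l,-a}(\tau)$.

The Weierstrass division values $\wp_{a,l}=(2\pi i)^{-2}\wp((a\tau+l)/N;\tau)$ transform in the same way with weight 2. Therefore
$$\sum_{(a,l)\ne(0,0)}Z_{a,l}\,\wp_{a,l}$$
is a weakly holomorphic modular form of weight 2 for $SL_2(\mathbb Z)$. Its constant term is zero by the residue theorem.

Up to an additive constant,
$$\wp_{a,l}=\sum_{\pm}\ \sum_{\substack{b,m\ge1\\ b\equiv\pm a\ (N)}}m\,\mathbf e(\pm lm/N)\,q^{bm/N}-2\sum_{r\ge1}\sigma_1(r)q^r.$$
The additive constant is irrelevant, since no $Z_{a,l}$ has a constant term. The displayed series vanishes for $(a,l)=(0,0)$, so we may sum over all pairs. Summing over $l$, we find that
$$2N\sum_{b,m\ge1}mF_{b,m}\,q^{bm/N}-2N\sum_{a\bmod N}F_{a,0}\sum_{r\ge1}\sigma_1(r)q^r$$
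has constant term zero. By (2) and Lemma 3.1, the polar part of $\sum_aF_{a,0}$ is $q^{-1}$. Hence
$$\sum_{\substack{(b,m)\in M\\ b,m\ge1}}m\,\dim\varphi(b,m)_{1-bm/N}=1,\tag{3}$$
where the subscript denotes the weight.

So exactly one pair contributes, and it has the form $(b,1)$. By (2), $d=\varphi(b,1)$ is nonzero. It is therefore a root, of level $k=N/b$. Now $0=kd=\varphi(N,k)$ forces $N\mid k$, so $b=1$.

Any root over $g$ is $\varphi(1,m)$ with $0<m<N$, and so contributes to (3). Thus $d$ is the only one.

Since $(1,1)\in M$, we have $nQ(x_0)=1/h$. The same statement for a generator $g^a$ gives $a^2\equiv1\pmod h$.

If $n=h=2$, then $\varphi(2,2)=0$, and the vacuum would contribute 2 to (3). ∎

The lowest weight space of every $V(g)$ is therefore one-dimensional. Consequently **every abelian subgroup $A\leq G$ is pointed, and $D_A$ has exactly one root $d_g$ over each $g\neq1$.** There are no roots over 1. We write $r_g$ for the reflection in $d_g$.

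For a cyclic group we now take $x_0=d_g$, so that $s=1$. If $a\bar a\equiv1\pmod N$, then
$$d_{g^a}=\varphi(a,\bar a),\qquad r_{g^a}\varphi(b,m)=\varphi(-a^2m,-\bar a^2b).\tag{4}$$
If $g$ has odd order, then $h(g)\mid3$, by taking $a=2$ in Proposition 3.4.

## 4. Local structure of $G$

An element is *real* if it is conjugate to its inverse. The four-group counts as dihedral.

**Lemma 4.1.**

(a) *Every $g\in G$ is conjugate to $g^{a^2}$ for all $a$ coprime to its order.*

(b) *Let $x,y$ be commuting elements of distinct prime orders $p,\ell$, with $h(x)=h(y)=1$. Then $x$ is conjugate to $x^\ell$.*

*Proof.* (a) By (4), $r_{g^a}r_g$ sends $\varphi(b,m)$ to $\varphi(a^2b,\bar a^2m)$. This map preserves $H$. Apply (O4).

(b) Put $g=xy$. Then $h(g)=1$ by (1), so $D=(\mathbb Z/p\ell)^2$. Its $p$-part consists of the elements $[a,b]=\varphi(\ell a,\ell b)$ with $a,b\in\mathbb F_p$, and $Q[a,b]=\ell ab/p$.

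The root over $g^\ell$ has level $p$, so it is $[1,\ell^{-1}]$. Its reflection sends $[a,b]$ to $[-\ell b,-\ell^{-1}a]$ and fixes the $\ell$-part. Also $r_g[a,b]=[-b,-a]$.

Thus $r_{g^p}r_{g^\ell}r_g$ acts on the $p$-part by $[a,b]\mapsto[\ell a,\ell^{-1}b]$, and symmetrically on the $\ell$-part. It preserves $H$, and (O4) applies. ∎

**Lemma 4.2.** *The product of two involutions of $G$ has order at most 6.*

*Proof.* Let $g$ be an involution, so that $d_g$ has level 2. The VOA $U$ in the proof of Lemma 3.2 contains the simple affine VOA of $\mathfrak{sl}_2$ at level 2. The commutant of $\mathfrak h$ in this affine VOA is the Ising VOA $L(\frac12,0)$. Let $e\in V^g$ be its conformal vector.

In an integrable level 2 module, the vectors with odd coroot eigenvalue form the $L(\frac12,\frac1{16})$-isotypic component. On $W(x)\otimes\mathcal F(\mu)$, the coroot eigenvalue is $2B(x,d_g)$ modulo 2. Taking $x\in H$ shows that $g$ is the Miyamoto involution $\tau_e$.

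Since $V_1=0$, the idempotent $e/2$ is a primitive axis of Monster type $(\frac14,\frac1{32})$ in the algebra $V_2$ [Mi1]. By the Norton–Sakuma theorem in characteristic zero [FMS, Theorem 1.6], two such axes $e/2$ and $f/2$ generate a Norton–Sakuma algebra. In particular, $e$ and $f$ together have at most six images under $\langle\tau_e,\tau_f\rangle$.

Every reflection of this dihedral group is the Miyamoto involution of one of these images. So $\tau_e\tau_f$ has order at most 6. ∎

**Lemma 4.3.** *$G$ has no element of order $p^2$ for an odd prime $p$. If $g$ has order 4, then $h(g)=2$, and*
$$B(x,d_{g^2})=2Q(x)-\tfrac14\quad\text{for every $x$ over $g$.}\tag5$$

*Proof.* Let $g$ have order $p^2$, where $p$ is any prime. By (1) and Proposition 3.4, $h\mid p$ and $d_{g^p}=\varphi(p,m)$ has level $p$.

The condition $Q(d_{g^p})=1/p$ gives $m\equiv h\pmod{ph}$. By (2), the condition $pd_{g^p}=0$ gives $m\equiv-p\pmod{ph}$. So $ph$ divides $p+h$, which forces $p=h=2$.

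Then $m\equiv\pm2\pmod8$. By (3), $\varphi(2,2)$ is not a root. So $d_{g^2}=\varphi(2,-2)$. Pairing this with $\varphi(1,m')$ gives (5). ∎

**Lemma 4.4.** *$G$ has no noncyclic abelian subgroup of order 8. Every 2-subgroup is cyclic, dihedral, generalized quaternion or semidihedral, and $|G|_2\le16$.*

*Proof.* First let $A$ be a four-group, with roots $d_1,d_2,d_3$. They have order 2, and $Q(d_i)=\frac12$. If they were pairwise orthogonal, they would generate a self-orthogonal subgroup, which has order at most 4. Then $d_3=d_1+d_2$ and $Q(d_3)=0$, which is false.

So we may assume $B(d_1,d_2)=\frac12$. Then $d_3=r_{d_1}(d_2)=d_1+d_2$, and all three pairings equal $\frac12$. Thus, for distinct involutions $t,z$ in any abelian subgroup,
$$B(d_t,d_z)=\tfrac12,\qquad d_{tz}=r_t(d_z)=d_t+d_z.\tag6$$

If $\langle t,z,u\rangle\cong(\mathbb Z/2)^3$, then $B(d_u,d_{tz})=\frac12+\frac12=0$. This contradicts (6).

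Suppose $\langle g\rangle\times\langle t\rangle\cong\mathbb Z/4\times\mathbb Z/2$, and put $z=g^2=(gt)^2$. The element $d_g+d_t$ lies over $gt$, and $2Q(d_g+d_t)=2Q(d_g)=\frac14$. By (5), both $d_g$ and $d_g+d_t$ are orthogonal to $d_z$. This also contradicts (6).

So every four-subgroup of a 2-subgroup $T$ is self-centralizing in $T$. If $T$ has a four-subgroup, it is dihedral or semidihedral by Suzuki's lemma. Otherwise $T$ is cyclic or generalized quaternion.

Suppose $g$ has order 16. By Lemma 4.1(a), some $u$ conjugates $g$ to $g^9$. Replacing $u$ by an odd power, we may assume it is a 2-element. Then $\langle g,u\rangle$ is a nonabelian 2-group whose centre contains $g^2$, of order 8. But the nonabelian groups in our list have centre of order 2. So there is no element of order 16, and $|G|_2\le16$. ∎

**Lemma 4.5.** *Let $A\neq1$ be an elementary abelian $p$-subgroup of $G$, with $p\ge5$. Let $1\ne g\in A$, and let $a\in\mathbb F_p^\times$ with $a^2\neq1$. Then some element of $N_G(A)$ sends $g$ to $g^{a^2}$ and centralizes a complement of $\langle g\rangle$ in $A$. Moreover, if $49$ divides $|G|$, then so does $9$.*

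*Proof.* The group $D$ is generated by $H$ and the roots, so it is an $\mathbb F_p$-space. Put $v=d_{g^a}-ad_g\in H$. By (4), $B(v,d_g)=(\bar a-a)/p\neq0$. So $P=\langle d_g,v\rangle$ is a nondegenerate plane. It maps isomorphically onto $D_{\langle g\rangle}$, and
$$H=\langle v\rangle\oplus(H\cap P^\perp).$$
The isometry $\theta_g=r_{g^a}r_g$ is trivial on $P^\perp$ and multiplies $v$ by $\bar a^2$. So it preserves $H$, and (O4) gives the required element.

If $49$ divides $|G|$, Lemma 4.3 lets us take $A\cong(\mathbb Z/7)^2$. Take $a=2$, and choose $1\ne g'\in A$ fixed by $\theta_g$. Then $\theta_g$ fixes the roots over $\langle g'\rangle$, and so commutes with $\theta_{g'}$. These two maps induce a group of order 9 on $A$. ∎

**Lemma 4.6.** *No prime $p\equiv1\pmod4$ other than 5 divides $|G|$. There is no element of order 10, and $|G|_5\le5$.*

*Proof.* Let $x$ have prime order $p\equiv1\pmod4$, and choose $a$ with $a^2\equiv-1\pmod p$. By (4), $d_x$ and $d_{x^a}$ are orthogonal, and $r_xr_{x^a}=-1$ on $D_{\langle x\rangle}$.

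Let $w$ be the involution given by Lemma 3.2(b), and let $t\in G$ extend it. Then $t$ inverts $x$. Also $t^2$ lies in $\langle x\rangle$ and commutes with $t$, so $t^2=1$. Thus $x$ is a product of two involutions, and $p=5$ by Lemma 4.2.

Suppose an involution $z$ commutes with $x$. It fixes the two roots, so it commutes with $w$. Hence it permutes the five extensions of $w$ and centralizes one of them. So $N_G(\langle x\rangle)$ contains a four-group.

By Lemma 4.1(b), $N_G(\langle x\rangle)$ maps onto $\operatorname{Aut}\langle x\rangle\cong\mathbb Z/4$. So do its Sylow 2-subgroups. Among the groups of Lemma 4.4, only the cyclic ones have such a quotient. This contradiction shows that there is no element of order 10.

If $25$ divided $|G|$, there would be a subgroup $(\mathbb Z/5)^2$. Lemma 4.5 with $a=2$ would give an element of even order centralizing an element of order 5. We have just excluded this. ∎

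**Lemma 4.7.** *We have $|G|_3\le27$. An element $y$ of order 3 is real if it commutes with an element of order 2 or 5, or if $9$ divides $|G|$.*

*Proof.* If $h(y)=3$, then $d_y$ generates $D_{\langle y\rangle}\cong\mathbb Z/9$. So $r_y=-1$, and $y$ is real by (O4). If $h(y)=1$ and $y$ commutes with an element of order 2 or 5, then $y$ is real by Lemma 4.1(b).

Now let $A$ be an elementary abelian 3-group. For $x$ over $g\in A$, the value $9Q(x)\bmod3$ depends only on $g$. This defines a quadratic form on $A$. Its value is 0 if $h(g)=1$, and 1 if $h(g)=3$.

A quadratic form over $\mathbb F_3$ that omits the value $-1$ has rank at most 1. So the elements with $h=1$ form a subgroup $A_0$ of index at most 3.

*Claim. If $1\ne y\in A_0$ and $g\in A\setminus\langle y\rangle$, then $B(d_y,d_g)=0$.*

First let $g\notin A_0$. Since $9B(d_y,d_g)$ is a multiple of 3, the root $r_g(d_y)$ lies over $y$. So it equals $d_y$. As $d_g$ has order 9, the pairing vanishes.

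Next let $g\in A_0$. The group $D_{\langle y,g\rangle}$ is $\mathbb F_3^4$, with a split form because $H$ is an isotropic plane. Its roots are $\pm d_1,\dots,\pm d_4$, where $d_1=d_y$ and $d_2=d_g$.

Suppose $B(d_1,d_2)\neq0$. After a sign change, $B(d_1,d_2)=\frac23$, and we may take $d_3=d_1+d_2$. Each of $r_{d_1}$ and $r_{d_2}$ permutes $\pm d_1,\pm d_2,\pm d_3$, and so preserves $\pm d_4$. Hence $d_4$ is orthogonal to $d_1$ and $d_2$.

Then $d_1-d_2$ is a nonzero isotropic vector orthogonal to the anisotropic plane $\langle d_1,d_4\rangle$. But in a split 4-space, the complement of an anisotropic plane is anisotropic. This proves the claim.

Suppose $|A|=27$, so that $|D|=3^6$. If $A=A_0$, thirteen orthogonal roots generate a subgroup of order $3^{13}$. Otherwise the roots over $A_0$ generate a nondegenerate subgroup of order $3^4$. Its complement has order 9 but contains the other 18 roots. Both cases are impossible.

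Every group of order 81 has an abelian subgroup of order 27, and $G$ has no element of order 9. Hence $|G|_3\le27$.

Finally, suppose $9$ divides $|G|$ and $h(y)=1$. Then $y$ lies in some $A\cong(\mathbb Z/3)^2$. If $A=A_0$, the product of the four orthogonal reflections is $-1$, and $y$ is real. Otherwise take $g\in A\setminus A_0$. The reflection $r_g$ preserves $H$, because $3d_g\in H$. An extension to $V$ inverts $g$ and, by the claim, centralizes $y$. It has even order, so $y$ commutes with an involution and is real. ∎

**Lemma 4.8.** *$G$ has no element of order 24.*

*Proof.* Let $g$ of order 8 commute with $y$ of order 3. By (1) and Lemma 4.3, $h(g)=4$ and $N=32$. Since $2d_{g^4}=0$, equation (2) shows that $d_{g^4}$ is $\varphi(4,-4)$ or $\varphi(4,12)$.

For the generator $\chi=\varphi(0,4)$ of $H$, we have $r_{g^4}\chi=\chi+d_{g^4}$. By (4) and (2), $r_gr_{g^4}\chi$ is $-\chi$ in the first case and $3\chi$ in the second.

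Now $D_{\langle g,y\rangle}=D_{\langle g\rangle}\oplus D_{\langle y\rangle}$, and both reflections are trivial on the second summand. By (O4), some element of $C_G(y)$ normalizes $\langle g\rangle$ without centralizing it. So 16 divides $|C_G(y)|$. As $y$ is real by Lemma 4.7, 32 divides $|G|$. This contradicts Lemma 4.4. ∎

## 5. Proof of Theorem B(2) and (3)

Let $F$ be the Fitting subgroup of $G$, and let $E$ be the product of the components of $G$. Recall that $C_G(EF)=Z(F)$.

We use the following classical results. The Sylow 2-subgroups of a nonabelian simple group are neither cyclic nor generalized quaternion (Feit–Thompson, Burnside, Brauer–Suzuki). If they are dihedral, the group is $A_7$ or $PSL_2(q)$ with $q\geq5$ odd [GW]. If they are semidihedral, it is $M_{11}$, $PSL_3(q)$ or $PSU_3(q)$ with $q$ odd [ABG].

The conclusion of Lemma 4.2 passes to subgroups, and to quotients by normal subgroups of odd order.

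**Step 1: normal $p$-subgroups with $p\geq7$.** Suppose $O_p(G)\neq1$ for some $p\ge7$. Let $A$ be a minimal normal $p$-subgroup. By Lemma 4.5, the determinant of the action of $G$ on $A$ takes every nonzero square value.

By Lemma 4.6, $(p-1)/2$ is odd. So $G$ has a cyclic quotient of odd order $(p-1)/2$. Every element of odd order is conjugate to its fourth power, so this quotient has order 3. Thus $p=7$.

Let $K$ be the kernel of this quotient map. By Lemma 4.3, there is an element $y\notin K$ of order 3. It is not real. Lemmas 4.7 and 4.5 give $|G|_3=3$ and $|G|_7=7$.

By coprime action, $y$ normalizes a Sylow 2-subgroup and a Sylow 5-subgroup of $K$. By Lemma 4.7, it has no nontrivial fixed points in either. Hence $|G|_5=1$. By Lemma 4.4, the Sylow 2-subgroup is trivial or a four-group.

**Step 2: automorphisms of $F$.** We now know that $F=O_2\times O_3\times O_5\times O_7$, with $|O_5|\leq5$ and $|O_7|\le7$. Each of $O_2$ and $O_3$ is generated by two elements, by Lemma 4.4 and the proof of Lemma 4.7. Since $GL_2(2)$ and $GL_2(3)$ are $\{2,3\}$-groups, so is $\operatorname{Aut}F$.

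**Step 3: the case $E=1$.** Here $G/Z(F)$ embeds in $\operatorname{Aut}F$. If $O_7\neq1$, then $|G|$ divides $4\cdot3\cdot7=84$ by Step 1. Otherwise $|G|$ divides $16\cdot27\cdot5=2160$.

**Step 4: the possible components.** Suppose $E\ne1$. In each 2-group of Lemma 4.4, every noncyclic subgroup contains its centralizer. Distinct components commute, have noncyclic Sylow 2-subgroups, and meet centrally. So there is only one component. Put $S=E/Z(E)$.

Suppose $S$ is $PSL_3(q)$ or $PSU_3(q)$ with semidihedral Sylow 2-subgroups. Then $Z(E)$ has odd order, as $|G|_2\le16$. The subgroup $SO_3(q)\cong PGL_2(q)$ of $S$ contains a dihedral group of order $2(q+1)$. So $q\le5$ by Lemma 4.2. But then $|S|$ is divisible by 13, 32 or 125, which is impossible.

Suppose $S=PSL_2(q)$ with $q=p^f$. Let $m$ be the odd one of $(q\pm1)/2$, and let $x\in S$ have order $m$. The only powers of $x$ conjugate to it in $\operatorname{Aut}S$ are the $x^{\pm p^i}$ with $0\le i<f$. Apply Lemma 4.1(a) to a lift of $x$ of odd order. This gives $4\equiv\pm p^i\pmod m$.

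If $f=1$, then $m\in\{3,5\}$, so $q\in\{5,7,11\}$. If $f>1$, then $(q-1)/2\leq4+q/3$, so $q\in\{9,25,27\}$. In the last two cases 13 divides $|S|$. Hence
$$S\in\{A_5,\ A_6,\ PSL_2(7),\ PSL_2(11),\ A_7,\ M_{11}\}.$$

**Step 5: the case $E\neq1$.** The group $E$ is perfect and its order is divisible by 3. It cannot lie in the subgroup $K$ of Step 1, so $O_7=1$. Also $O_5=1$, since there is no element of order 10.

Put $C=C_G(E)$. Then $C/Z(F)$ embeds in $\operatorname{Aut}F$, so $C$ is a $\{2,3\}$-group. Moreover $G/C$ embeds in $\operatorname{Aut}S$, and $\operatorname{Out}S$ is a 2-group.

If $S$ is $A_5$ or $A_6$, then $G$ is a $\{2,3,5\}$-group, and $|G|$ divides 2160. Assume $S$ is one of the other four groups.

*Suppose $|C|$ is odd.* The groups $PGL_2(7)$, $PGL_2(11)$ and $S_7$ contain dihedral subgroups of order 14 or 22. So $G/C\cong S$ by Lemma 4.2, and $G=EC$. The centre of the 3-group $C$ is then central in $G$. A central element of order 3 would commute with an involution without being real, contrary to Lemma 4.7. Thus $C=1$ and $G\cong S$.

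*Suppose $|C|$ is even.* There is no element of order 10, so $S=PSL_2(7)$. There is no subgroup $(\mathbb Z/2)^3$, so $E=SL_2(7)$. This contains a Sylow 2-subgroup of $G$. Hence $G=EC$, and $C$ is the direct product of $Z(E)$ and a 3-group. The 3-group is trivial as before, so $G\cong SL_2(7)$.

This proves (2).

**Step 6: element orders.** If $|G|$ divides 2160, there are no elements of order 9, 10, 16 or 24. So the orders lie in $\{1,2,3,4,5,6,8,12,15\}$.

If $O_7\neq1$, Step 1 shows that an element of order 3 centralizes neither an involution nor $O_7$. So the orders lie in $\{1,2,3,7,14\}$.

The five named groups have element orders in $\{1,\dots,8,11,14\}$. Together with Lemma 4.4, this proves (3). Theorems B and A follow. ∎
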